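\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ann}{ann}

\begin{document}

\title{Projectively Simple Rings without Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, a generic quadratic algebra with
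$n\geq 4$ generators and $r$ relations is projectively simple if and only
if $r=n^2/4$. Thus on the Golod--Shafarevich boundary a generic algebra has
exponential growth, but any one further relation, of any degree, makes it
finite-dimensional. These algebras are Koszul domains of global dimension
two, and we show that they have no finitely generated modules of
GK-dimension one. This answers a question of Reichstein, Rogalski and
Zhang by finitely presented examples, the smallest of which has four
generators and four relations. The proof degenerates ideals of the algebra
to systems of constraints preserved by the Hamiltonian of a spin chain.
\end{abstract}

\subjclass[2020]{16W50, 16S37, 16S38, 16P90, 14A22}

\keywords{Projectively simple ring, just infinite algebra, generic
quadratic algebra, Golod--Shafarevich inequality, point module,
GK-dimension}

\maketitle

\tableofcontents

\setcounter{section}{-1}
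\section{Introduction}

Throughout, $k$ is a field of characteristic zero. This paper is concerned
with the following question: must a simple object of noncommutative
projective geometry have any points? The simple objects are the
\emph{projectively simple} algebras of Reichstein, Rogalski and Zhang
\cite{RRZ}, that is, the infinite-dimensional, locally finite
$\mb{N}$-graded algebras whose proper graded factor rings are all
finite-dimensional. The points, in the widest sense, are the finitely
generated graded modules of GK-dimension one.

By \cite[Theorem 0.4]{RRZ}, the existence of a single point module has
drastic consequences. Over an algebraically closed field, it forces a
strongly noetherian projectively simple algebra generated in degree one to
agree in large degree with a twisted homogeneous coordinate ring. The
authors go on to ask, in \cite[\S 2]{RRZ}, whether a projectively simple
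ring can fail to have finitely generated modules of GK-dimension one. The
na\"{\i}ve blowups of \cite[Example 2.5]{RRZ} have many point modules. So do
the projectively simple monomial algebras, which correspond to minimal
subshifts and whose points were described by Bell and Greenfeld \cite{BG}.

We show that projectively simple rings without points exist, and that for
the right number of relations they are the typical case. A quadratic
algebra with $n$ generators and $r$ relations is called \emph{generic} if
the $rn^2$ coefficients of its relations are algebraically independent
over $\mb{Q}$. Over $\mb{C}$ this only excludes countably many
hypersurfaces in the space of relations.

\begin{theorem} (Theorem~\ref{thm:generic})
\label{thm0.1}
Let $A$ be a generic quadratic algebra with $n\geq 4$ generators and $r$
relations. Then $A$ is projectively simple if and only if $r=n^2/4$.
\end{theorem}

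The algebras which appear at the critical value have the following
properties.

\begin{theorem} (Proposition~\ref{prop:basic}, Theorem~\ref{thm:simple},
Theorem~\ref{thm:growth})
\label{thm0.2}
Let $m\geq 2$, and let $A$ be a generic quadratic algebra with $2m$
generators and $m^2$ relations.
\begin{enumerate}
\item $A$ is a Koszul domain of global dimension $2$ with Hilbert series
$(1-mt)^{-2}$.
\item Every nonzero two-sided ideal of $A$, graded or not, has finite
codimension.
\item Every finitely generated infinite-dimensional left or right
$A$-module has GK-dimension at least $13/12$. In particular, $A$ has no
finitely generated module of GK-dimension one.
\end{enumerate}
\end{theorem}

We have not tried to optimize the constant in (c). One transcendental
parameter is enough for the proof, so there are completely explicit
examples.

\begin{example}
\label{ex0.3}
Let $\eps\in k$ be transcendental over $\mb{Q}$. The conclusions of
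Theorem~\ref{thm0.2} hold, with $m=2$, for the algebra with generators
$x_1,x_2,y_1,y_2$ and the four relations
\begin{gather*}
(1+\eps^2)(x_1y_j-y_1x_j-x_1x_j)+\eps\, y_1(y_1+y_2+y_j)=0,\\
(1+\eps^2)(x_2y_j-y_2x_j)-x_2x_j+\eps^2y_2y_j+2\eps\, y_2(y_1+y_2+y_j)=0,
\end{gather*}
where $j=1,2$; see Lemma~\ref{lem:examples}(b).
\end{example}

Let us compare these statements with earlier work. The number $n^2/4$ is
the threshold in the theorem of Golod and Shafarevich \cite{GS}; see
\cite{Er} for a survey. Below it one can always add a relation of large
degree and keep the algebra infinite-dimensional. Hence no projectively
simple quadratic algebra on $2m$ generators has fewer relations than ours.
The Hilbert series, global dimension and Koszulity of generic algebras with
$r\leq n^2/4$ are known from the work of Anick \cite{An}; see also
\cite[Chapter 6]{PP}. The substance of Theorem~\ref{thm0.2} is therefore in
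parts (b) and (c). Above the threshold one looks for \emph{some} relations
giving a finite-dimensional algebra. For instance, Iyudu and Shkarin
\cite{IS} found such relations for all $r>(n^2+n)/4$. Part (b) says that at
the threshold \emph{every} additional relation does this, and the
finite-dimensionality of generic algebras with $r>n^2/4$ follows from it in
a few lines.

Smoktunowicz \cite{Sm} used infinitely many generic relations to construct
Golod--Shafarevich algebras with no infinite-dimensional factor of finite
GK-dimension; for results in the opposite direction see \cite{SB}. Such an
algebra has a projectively simple factor by Zorn's lemma, but this gives no
control over the presentation or the zero divisors of the factor. The
closest analogue of Theorem~\ref{thm0.2}(b) seems to lie in group theory.
Our algebra has the Hilbert series of a tensor product of two free
algebras, and one may compare it with the just infinite lattices in
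products of two trees of Burger and Mozes \cite{BM}. The proofs are
unrelated.

We argue by degeneration. Let $C$ be an $m$-dimensional vector space. The
algebra $A$ is a deformation of the Segre product of the Jordan plane with
the free algebra $k\langle C\rangle$. Although this product is far from
commutative, limits of ideals of $A$ satisfy a constraint like the one which
says that the classical limit of an ideal is a Poisson ideal. The role of
the bracket is played by the nearest-neighbour Hamiltonian
\[
H(c_1c_2\cdots c_N)=\sum_{i=1}^{N-1}c_1\cdots c_{i-1}\,a(c_i)\,b(c_{i+1})\,
c_{i+2}\cdots c_N \qquad (c_i\in C),
\]
where $a,b\in\GL(C)$ give the direction of the deformation. We then prove
that $H$ leaves no interesting ideal invariant.

\begin{proposition} (Proposition~\ref{prop:Hsimple})
\label{prop0.4}
For suitable $a$ and $b$, every nonzero graded ideal $J$ of
$k\langle C\rangle$ with $H(CJC)\subseteq J$ has finite codimension.
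\end{proposition}

The degenerations are set up in Sections~\ref{sec1}--\ref{sec3}, and
Section~\ref{sec4} contains the computations with $H$. These use three
familiar ideas: following the term of largest support in an iterated
commutator, as in the study of conserved quantities of spin chains
\cite{Sh}; controlling a chain from one of its ends \cite{BBBG}; and the
argument showing that the largest differential ideal inside a prime ideal is
prime \cite[3.3.2]{Di}. Parts (b) and (c) of Theorem~\ref{thm0.2} are proved
in Sections~\ref{sec5} and~\ref{sec6}, and Theorem~\ref{thm0.1} in
Section~\ref{sec7}.

We end with what is not proved here. Our algebras have exponential growth,
so they are not noetherian \cite{SZ}, and we do not know whether a
\emph{noetherian} projectively simple ring must have a point. We also do not
know whether Theorem~\ref{thm0.2} holds in positive characteristic.

\section{Graded algebras and specialization}
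\label{sec1}

All fields have characteristic zero. We write $k\langle V\rangle$ for the
tensor algebra of a finite-dimensional space $V$, placed in degree $1$, and
$h_A(t)$ for the Hilbert series of a graded algebra $A$. Ideals are
two-sided unless we say otherwise. For GK-dimension we refer to \cite{KL}.
We begin by recalling two known results.

\begin{lemma} \cite[Lemmas 1.3 and 1.5]{RRZ}
\label{lem:RRZ}
Let $A$ be a finitely generated, connected graded, infinite-dimensional
algebra.
\begin{enumerate}
\item Some graded factor ring of $A$ is projectively simple.
\item If $A$ is projectively simple, then it is prime, and each of its
nonzero ideals, graded or not, has finite codimension.
\end{enumerate}
\end{lemma}

\begin{theorem} \cite{GS}
\label{thm:GS}
Suppose that $A$ has $n$ generators of degree $1$ and finitely many
homogeneous relations, $r_i$ of them in degree $i\geq 2$. Put
$f(t)=1-nt+\sum r_it^i$. Then $f(t)h_A(t)\geq 1$ coefficientwise. In
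particular, $A$ is infinite-dimensional if $f(t_0)\leq 0$ for some $t_0>0$.
\end{theorem}

Let $\mc{O}$ be a valuation ring of a field $K$, with maximal ideal
$\mf{m}$ and residue field $\kappa$. In a $K$-vector space with a given
basis, a vector is \emph{integral} if its coordinates lie in $\mc{O}$. The
\emph{reduction} $\ol{W}$ of a subspace $W\subseteq K^N$ is the image of
$W\cap\mc{O}^N$ in $\kappa^N$.

\begin{lemma}
\label{lem:reduction}
We have $\dim_\kappa\ol{W}=\dim_K W$. The reduction of a graded ideal of
$K\langle V\rangle$ is a graded ideal of $\kappa\langle V\rangle$ with the
same Hilbert series.
\end{lemma}

\begin{proof}
The module $\mc{O}^N/(W\cap\mc{O}^N)$ is finitely generated and
torsionfree, hence free. So $W\cap\mc{O}^N$ is a direct summand of rank
$\dim W$. The second statement follows from the first, since products of
integral elements are integral.
\end{proof}

\section{Two degenerations}
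\label{sec2}

Fix $m\geq 2$. Let $S$ have basis $x,y$, let $C$ have basis
$e_1,\dots,e_m$, and let $V=S\otimes C$, with basis $x_i=x\otimes e_i$,
$y_i=y\otimes e_i$. We use the same letters over every field, and identify
$V^{\otimes N}$ with $S^{\otimes N}\otimes C^{\otimes N}$. A \emph{word} is
a monomial in the $e_i$. In this section we isolate the two consequences of
genericity that we need.

The first concerns a twisted Segre product. Let $\kappa$ be algebraically
closed, and define graded automorphisms of $\kappa[x,y]$ by
\[
\sigma_1\colon (x,y)\mapsto(x,x+y),\qquad
\sigma_2\colon (x,y)\mapsto(x+y,y),\qquad
\sigma_i=\mathrm{id}\ \ (i>2).
\]
For a word $w=e_{i_1}\cdots e_{i_N}$ of length $|w|=N$, put
$\sigma_w=\sigma_{i_1}\cdots\sigma_{i_N}$. Let
\[
B=\bigoplus_w \kappa[x,y]_{|w|}\,w,\qquad
(fw)(f'w')=f\sigma_w(f')\,ww'.
\]

\begin{lemma}
\label{lem:B}
$B$ is a domain with Hilbert series $(1-mt)^{-2}$. It is generated by
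$B_1=V$, with the $m^2$ defining relations
\[
\beta_{ij}=x_iy_j-y_ix_j-\delta_{i1}\,x_ix_j+\delta_{i2}\,y_iy_j .
\]
\end{lemma}

\begin{proof}
Clearly $\dim B_N=(N+1)m^N$. Order the words by length and then
lexicographically. The leading term of a product is the product of the
leading terms, so $B$ is a domain. On the summand $S^{\otimes N}\otimes w$,
the map $\kappa\langle V\rangle\to B$ applies an automorphism to each factor
$S$ and then multiplies the factors in $\kappa[x,y]$. The multiplication map
$S^{\otimes N}\to\kappa[x,y]_N$ is onto, and its kernel is spanned by the
tensors which are antisymmetric in two adjacent factors. Thus $B$ is
quadratic, with one relation for each word $e_ie_j$, and one checks that
$\beta_{ij}$ maps to zero.
\end{proof}

\begin{lemma}
\label{lem:Bfactor}
If $I$ is a nonzero graded ideal of $B$, then $\dim(B/I)_N<m^N$ for some
$N$.
\end{lemma}

\begin{proof}
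The leading terms of the elements of $I$ span an ideal with the same Hilbert
series. So we may assume that $I=\bigoplus_w I_w\,w$, with
$I_w\subseteq\kappa[x,y]_{|w|}$. Choose $0\neq f\in I_w$ with $|w|\geq 1$.
The $g\in\SL_2(\kappa)$ for which $f$ and $\sigma_wg(f)$ are coprime form a
nonempty open set. The semigroup generated by $\sigma_1$ and $\sigma_2$ is
Zariski dense in $\SL_2$, because its closure contains both root subgroups.
Hence $f$ and $\sigma_{ww'}(f)$ are coprime for some word $w'$.

Let $v=ww'w$ and $d=|v|$. The space $I_v$ contains all multiples of degree
$d$ of these two coprime forms. As $d\geq 2|w|$, it is all of
$\kappa[x,y]_d$. Then $I$ contains the whole summand of $B$ belonging to any
word in which $v$ occurs. Therefore
$\dim(B/I)_{ds}\leq(ds+1)(m^d-1)^s$, which is less than $m^{ds}$ for large
$s$.
\end{proof}

The second degeneration depends on a pair of matrices.

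\begin{lemma}
\label{lem:ab}
There exist $a,b\in\GL_m(\mb{Q})$ with the following properties.
\begin{enumerate}
\item Each of $a,b$ has $m$ distinct positive rational eigenvalues.
\item The commutator $u=ab-ba$ is invertible.
\item In an eigenbasis of either matrix, all off-diagonal entries of the
other are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a=\operatorname{diag}(1,\dots,m)$ and $b=gag^{-1}$. Conditions (b) and
(c) are Zariski open in $g\in\GL_m$, so it suffices to satisfy each
separately. If $g=1+sZ$, then $g^{\pm1}ag^{\mp1}=a\pm s[Z,a]+O(s^2)$. For
general $s$, condition (c) holds if all entries of $Z$ are $1$. Condition
(b) holds if $Z$ is the matrix of an $m$-cycle, for then $[a,[Z,a]]$ is
invertible.
\end{proof}

We fix such a pair once and for all. For $m=2$ we take
$a=\left(\begin{smallmatrix}1&0\\0&2\end{smallmatrix}\right)$ and
$b=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$. Put
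\[
\theta_{ij}=x_iy_j-y_ix_j-x_ix_j,\qquad
\gamma_{ij}=(y\otimes ae_i)(y\otimes be_j).
\]
The $\theta_{ij}$ define the Segre product mentioned in the introduction.

\begin{definition}
\label{def:admissible}
Let $A=k\langle V\rangle/(\rho_{ij})$, where $\rho_{ij}\in V\otimes V$ for
$1\leq i,j\leq m$. We call $A$ \emph{admissible} if there is an
algebraically closed field $K\supseteq k$ with valuation rings
$(\mc{O}_1,\mf{m}_1)$ and $(\mc{O}_2,\mf{m}_2)$, both containing $\mb{Q}$,
for which the following hold.
\begin{enumerate}
\item For some $c\in K^\times$ we have
$c\rho_{ij}\equiv\beta_{ij}\pmod{\mf{m}_1}$ for all $i,j$.
\item For some $0\neq\eps\in\mf{m}_2$ we have
$\rho_{ij}\equiv\theta_{ij}+\eps\gamma_{ij}\pmod{\eps\mf{m}_2}$ for all
$i,j$.
\end{enumerate}
\end{definition}

Both residue fields are then algebraically closed of characteristic zero.

\begin{lemma}
\label{lem:examples}
The algebra $A$ is admissible in each of the following cases.
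\begin{enumerate}
\item $A$ is generic.
\item $\rho_{ij}=\theta_{ij}+\eps\gamma_{ij}+\eps^2\beta_{ij}$, where
$\eps\in k$ is transcendental over $\mb{Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $K$ be an algebraic closure of $k(\eps)$, with $\eps$ an
indeterminate. Let $\xi$ be the list of coefficients of the elements
$(\rho_{ij}-\beta_{ij})/\eps$. Together with $\eps$ these are algebraically
independent over $\mb{Q}$. Extending the $\eps$-adic valuation of
$\mb{Q}(\xi)(\eps)$ to $K$ gives $\mc{O}_1$. The same construction with
$(\rho_{ij}-\theta_{ij}-\eps\gamma_{ij})/\eps^2$ gives $\mc{O}_2$.

(b) Extend to $K=\ol{k}$ the valuations of $\mb{Q}(\eps)$ at $\infty$ and at
$0$, and take $c=\eps^{-2}$.
\end{proof}

For $m=2$, case (b) is Example~\ref{ex0.3}. We can now prove
Theorem~\ref{thm0.2}(a).

\begin{proposition}
\label{prop:basic}
Let $A$ be admissible, and put $A_K=A\otimes_kK$.
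\begin{enumerate}
\item $A$ is a Koszul domain of global dimension $2$, and
$h_A(t)=(1-mt)^{-2}$. The reduction of the ideal $(\rho_{ij})$ modulo
$\mf{m}_1$ is $(\beta_{ij})$.
\item If $I$ is a nonzero graded ideal of $A_K$, then $\dim(A_K/I)_N<m^N$
for some $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We may work over $K$. Let $R=(\rho_{ij})$. Since
$\ol{R}\supseteq(\beta_{ij})$, Lemmas~\ref{lem:reduction} and~\ref{lem:B}
give $h_A(t)\leq(1-mt)^{-2}$. The opposite inequality follows from
Theorem~\ref{thm:GS} on multiplying by $(1-mt)^{-2}$. Thus equality holds,
and $\ol{R}=(\beta_{ij})$. The presentation of $A$ gives a complex
\[
0\to A(-2)^{m^2}\to A(-1)^{2m}\to A\to K\to 0,
\]
which is exact except possibly at the first nonzero term. Comparing Hilbert
series, we see that it is exact. So $A$ is Koszul of global dimension $2$.

Suppose that $fg\in R$, where $f,g\notin R$ are homogeneous. By
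Lemma~\ref{lem:reduction} there are homogeneous integral elements
$f'\in R+Kf$ and $g'\in R+Kg$ whose reductions do not lie in $\ol{R}$. But
$f'g'\in R$, which is impossible because $B$ is a domain.

(b) The preimage of $I$ in $K\langle V\rangle$ reduces to an ideal strictly
containing $(\beta_{ij})$. Now apply Lemma~\ref{lem:Bfactor}.
\end{proof}

\section{The Hamiltonian limit}
\label{sec3}

We now turn to Definition~\ref{def:admissible}(b). In order to treat modules
as well as factor rings, we allow our ideals to depend on a position.

For a vector space $U$ and integers $p\leq q$, put
$U_{pq}=U^{\otimes(q-p)}$. We label the tensor factors by the \emph{sites}
$p+1,\dots,q$, and think of the integer $i$ as a \emph{vertex} lying between
the sites $i$ and $i+1$. Concatenation gives products
$U_{pq}\times U_{qr}\to U_{pr}$.

\begin{definition}
Let $\mb{I}\subseteq\mb{Z}$ be an interval. An \emph{ideal on $\mb{I}$} is a
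family of subspaces $I_{pq}\subseteq U_{pq}$, for $p\leq q$ in $\mb{I}$,
such that $U_{p'p}I_{pq}U_{qq'}\subseteq I_{p'q'}$ for all
$p'\leq p\leq q\leq q'$ in $\mb{I}$. It is \emph{proper} if
$I_{pq}\neq U_{pq}$ for all $p\leq q$.
\end{definition}

For $Z\in\End(C)$ we write $Z_i$ for $Z$ acting at the site $i$. Given
scalars $t=(t_i)_{i\in\mb{Z}}$, define an operator on each $C_{pq}$ by
\[
H=\sum_{p<i<q}t_i\,a_ib_{i+1}.
\]
An ideal $J$ on $\mb{I}$, with $U=C$, is called \emph{$t$-stable} if
\[
H(C\,J_{pq}\,C)\subseteq J_{p-1,q+1}\qquad\text{whenever }p-1,\ q+1\in\mb{I}.
\]

Let $A$ be admissible. In the rest of this section reductions are taken
modulo $\mf{m}=\mf{m}_2$, and $\kappa$ is the residue field. For
$\lambda\in\kappa\cup\{\infty\}$ and a site $i$, define a linear form
$\phi_i^\lambda$ on $S$ by
\[
\phi^\lambda_i(x)=1,\quad\phi^\lambda_i(y)=\lambda+i\quad(\lambda\in\kappa),
\qquad\qquad \phi^\infty_i(x)=0,\quad\phi^\infty_i(y)=1 .
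\]
Together these give surjections $\phi^\lambda\colon V_{pq}\to C_{pq}$ over
$\kappa$, compatible with concatenation. Put
$t_i^\lambda=\phi_i^\lambda(y)\phi_{i+1}^\lambda(y)$, so that
\begin{equation}
\label{eq:t}
t^\lambda_i=(\lambda+i)(\lambda+i+1)\quad(\lambda\in\kappa),\qquad\qquad
t_i^\infty=1 .
\end{equation}

\begin{proposition}
\label{prop:limit}
Let $I=(I_{pq}\subseteq V_{pq})$ be an ideal on $\mb{I}$ over $K$, such that
each $I_{p,p+2}$ contains all the $\rho_{ij}$. Put
$J^\lambda_{pq}=\phi^\lambda(\ol{I_{pq}})$.
\begin{enumerate}
\item $J^\lambda$ is a $t^\lambda$-stable ideal on $\mb{I}$, and
$\codim J^\lambda_{pq}\leq\codim I_{pq}$.
\item Suppose that $\mb{I}$ is infinite and $I$ is proper. Then for any
$p\leq q$ in $\mb{I}$ there is a $\lambda$ with $J^\lambda_{pq}\neq C_{pq}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the copy of $S$ at the site $i$ we use the basis $X=x$, $Y=y-ix$, and we
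identify the copies with one another through these bases. Then
$\phi^\lambda_i$ no longer depends on $i$: it is evaluation at
$(X,Y)=(1,\lambda)$, or at $(0,1)$ if $\lambda=\infty$. At any two adjacent
sites,
\[
x\otimes y-y\otimes x-x\otimes x=X\otimes Y-Y\otimes X=:\omega .
\]
Hence at the sites $i,i+1$ the relations of $A$ say that, for a word $w$ of
length $2$,
\begin{equation}
\label{eq:rel}
\omega\otimes w\equiv-\eps\bigl((y\otimes y)\otimes a_ib_{i+1}w+\eta_w\bigr)
\pmod{I},
\end{equation}
where $\eta_w$ has coefficients in $\mf{m}$.

(a) Only stability needs proof. For $s\in S$ we have
\[
X\otimes s\otimes Y-Y\otimes s\otimes X=\omega\otimes s+s\otimes\omega,
\]
as one checks for $s=X$ and $s=Y$. Write
$\langle f\rangle=X\otimes f\otimes Y-Y\otimes f\otimes X$ for
$f\in S^{\otimes N}$. Using the identity in the first, second and last
factors gives
$\langle s\otimes f'\rangle=\omega\otimes f'\otimes s+s\otimes\langle f'\rangle$.
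By induction,
\begin{equation}
\label{eq:telescope}
\langle f\rangle=f^{(0)}+f^{(1)}+\dots+f^{(N)},
\end{equation}
where $f^{(j)}$ is obtained by permuting the factors of $f$ and then
inserting $\omega$ after the first $j$ of them.

Let $F=\sum_wf_w\otimes w\in I_{pq}$ be integral, where $w$ runs over the
words of length $N=q-p$, and let $c,c'$ be basis vectors of $C$. The element
\[
G=(X\otimes c)\,F\,(Y\otimes c')-(Y\otimes c)\,F\,(X\otimes c')
=\sum_w\langle f_w\rangle\otimes cwc'
\]
lies in $I_{p-1,q+1}$. Expand it by \eqref{eq:telescope}, and apply
\eqref{eq:rel} to the inserted copy of $\omega$ in each term. We obtain
$G\equiv-\eps G'$ modulo $I_{p-1,q+1}$, where $G'$ is integral and
\[
\phi^\lambda(\ol{G'})=\sum_{i=p}^{q}t_i^\lambda\,a_ib_{i+1}
\bigl(c\,\phi^\lambda(\ol{F})\,c'\bigr)=H\bigl(c\,\phi^\lambda(\ol{F})\,c'\bigr).
\]
Here we have used that evaluation of $f_w$ is unaffected by permuting its
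factors. Since $\eps\neq0$, we have $G'\in I_{p-1,q+1}$, and stability
follows.

(b) Let $\pi\colon V_{pq}\to\kappa[X,Y]_{q-p}\otimes C_{pq}$ be the map which
multiplies the factors $S$. Suppose that $J_{pq}^\lambda=C_{pq}$ for all
$\lambda$. Then $\pi(\ol{I_{pq}})$ generates a graded submodule of
$\kappa[X,Y]\otimes C_{pq}$ whose cokernel is supported at the origin, and so
has finite length. Consequently $\pi(\ol{I_{p'q'}})$ is the whole of
$\kappa[X,Y]_{q'-p'}\otimes C_{p'q'}$ for every sufficiently long interval
$[p',q']\subseteq\mb{I}$ containing $[p,q]$. By \eqref{eq:rel},
$\ol{I_{p'q'}}$ also contains the kernel of $\pi$. Hence
$I_{p'q'}=V_{p'q'}$, a contradiction.
\end{proof}

\section{Stable right ideals}
\label{sec4}

In this section we work over any field $\kappa$ of characteristic zero, and
we assume that \emph{all the $t_i$ are nonzero}. It is convenient to replace
vectors by operators, since $H$ then acts as a derivation.

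Let $E_{pq}=\End(C_{pq})$. We embed $E_{pq}$ in $E_{p'q'}$ for
$[p,q]\subseteq[p',q']$ by letting it act trivially at the new sites, and we
let $E$ be the union of these algebras. Operators which act at disjoint sets
of sites commute. The formula
\[
\partial F=\sum_{i\in\mb{Z}}t_i\,[a_ib_{i+1},F]
\]
defines a derivation of $E$, with $\partial E_{pq}\subseteq E_{p-1,q+1}$. For
$F\in E_{pj}$, only one term involves the site $j+1$:
\begin{equation}
\label{eq:split}
\partial F=\partial_{<j}F+t_j\,[a_j,F]\,b_{j+1},\qquad
\partial_{<j}F:=\sum_{i<j}t_i[a_ib_{i+1},F]\in E_{p-1,j}.
\end{equation}

The right ideals of $E_{pq}$ are the sets $\{F:\im F\subseteq W\}$, one for
each subspace $W\subseteq C_{pq}$. Given an ideal $J$ on $\mb{I}$, let
$\mc{R}(J)$ be the right ideal of $E$ generated by the $F\in E_{pq}$ with
$p,q\in\mb{I}$ and $\im F\subseteq J_{pq}$. If $\mb{I}=[p,q]$, then
$F\in E_{pq}$ lies in $\mc{R}(J)$ exactly when $\im F\subseteq J_{pq}$. If
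$\mb{I}=\mb{Z}$, then $F\in\mc{R}(J)$ exactly when this inclusion holds for
a large enough interval $[p,q]$.

On $C_{p-1,q+1}$ we have $\partial F=HF-FH$ for $F\in E_{pq}$. So if $J$ is
$t$-stable and $p-i,\,q+i\in\mb{I}$, then
\begin{equation}
\label{eq:iterate}
F\in E_{pq},\ \ \im F\subseteq J_{pq}\quad\Longrightarrow\quad
\im\partial^iF\subseteq J_{p-i,q+i}.
\end{equation}

We say that a right ideal $\mc{Q}\subseteq E$ is \emph{stable on $[p,q]$} if
$\partial(\mc{Q}\cap E_{pq})\subseteq\mc{Q}$. The next two lemmas show that
a nonzero proper stable right ideal is never prime, in a suitable sense. The
first produces two operators outside $\mc{Q}$, and the second shows that the
product of two such operators lies in $\mc{Q}$.

\begin{lemma}
\label{lem:control}
Let $\mc{Q}\neq E$ be a right ideal which is stable on $[p-2,q+2]$ and
contains a nonzero element of $E_{pq}$.
\begin{enumerate}
\item There are $p<j\leq q$ and $F\in\mc{Q}\cap E_{p-2,j}$ with
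$[a_j,F]\notin\mc{Q}$.
\item There are $p\leq j'<q$ and $G\in\mc{Q}\cap E_{j',q+2}$ with
$[b_{j'+1},G]\notin\mc{Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reversing the order of the sites interchanges $a$ and $b$, so we only prove
(a). Choose $j$ minimal with $\mc{Q}\cap E_{pj}\neq0$. Since
$1\notin\mc{Q}$, we have $j>p$. Suppose that $[a_j,F]\in\mc{Q}$, or
equivalently $a_jF\in\mc{Q}$, for all $F\in\mc{Q}\cap E_{p-2,j}$. Put
\[
\mc{Q}_0=\mc{Q}\cap E_{p-1,j},\qquad
\mc{N}=\{Z\in E_{p-1,j}:Z\mc{Q}_0\subseteq\mc{Q}_0\}.
\]
Then $\mc{N}$ is an algebra containing $a_j$. By \eqref{eq:split},
$\partial_{<j}$ maps $\mc{Q}_0$ into $\mc{Q}\cap E_{p-2,j}$. So for
$F\in\mc{Q}_0$, the right ideal $\mc{Q}$ contains
\[
a_j\,\partial_{<j}F-\partial_{<j}(a_jF)=t_{j-1}\,a_{j-1}u_j\,F,
\]
where $u=[a,b]$. Thus $a_{j-1}u_j\in\mc{N}$.

Let $e^{\mu\nu}$ be the matrix units at the site $j$ for an eigenbasis of
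$a$. The $e^{\mu\mu}$ are polynomials in $a_j$, so they lie in $\mc{N}$. For
$\mu\neq\nu$, the product $e^{\mu\mu}u_je^{\nu\nu}$ is a nonzero multiple of
$e^{\mu\nu}$, by Lemma~\ref{lem:ab}(a,c). Hence $a_{j-1}e^{\mu\nu}\in\mc{N}$
for $\mu\neq\nu$. Multiplying two of these gives
$a_{j-1}^2e^{\mu\mu}\in\mc{N}$, and summing over $\mu$ gives
$a_{j-1}^2\in\mc{N}$. The eigenvalues of $a^2$ are distinct, so $a^{-1}$ is
a polynomial in $a^2$. It follows that $\mc{N}$ contains every $e^{\mu\nu}$.

Now write a nonzero $F\in\mc{Q}\cap E_{pj}$ as $\sum F_{\mu\nu}e^{\mu\nu}$,
with $F_{\mu\nu}\in E_{p,j-1}$. Each coefficient
$F_{\mu\nu}=\sum_\tau e^{\tau\mu}Fe^{\nu\tau}$ lies in $\mc{Q}$. This
contradicts the minimality of $j$.
\end{proof}

\begin{lemma}
\label{lem:bridge}
Let $p<j\leq j'<q$ and $d=j'-j$. Let $\mc{Q}$ be a right ideal which is
stable on $[p-d,j']$. If $F\in\mc{Q}\cap E_{pj}$ and
$G\in\mc{Q}\cap E_{j'q}$, then
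\[
[a_j,F]\,[b_{j'+1},G]\in\mc{Q}.
\]
\end{lemma}

\begin{proof}
Put $F_i=\partial^iF$. Then $F_i\in\mc{Q}\cap E_{p-i,j+i}$ for $i\leq d+1$.
By \eqref{eq:split},
\[
[a_{j+i+1},F_{i+1}]=t_{j+i}\,[a_{j+i},F_i]\,u_{j+i+1}
\qquad\text{and}\qquad
[F_{d+1},G]=t_{j'}\,[a_{j'},F_d]\,[b_{j'+1},G].
\]
Therefore
\[
[F_{d+1},G]=t_jt_{j+1}\cdots t_{j'}\;[a_j,F]\,[b_{j'+1},G]\;
u_{j+1}\cdots u_{j'} .
\]
The left side is a commutator of two elements of the right ideal $\mc{Q}$,
so it lies in $\mc{Q}$. The $t_i$ are nonzero and $u$ is invertible, so the
lemma follows.
\end{proof}

Finally we explain where ``prime'' stable right ideals will come from. Let
$\mc{P}$ be any right ideal of $E$. The \emph{order} of $F\in E$ is the
least $r\geq 0$ with $\partial^rF\notin\mc{P}$, or $\infty$ if there is
none. By the Leibniz rule, the set $\mc{P}_r$ of operators of order at least
$r$ is a right ideal, for $0\leq r\leq\infty$.

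\begin{lemma}
\label{lem:leibniz}
Let $F\in E_{pj}$ and $G\in E_{j'q}$ have finite orders $r$ and $s$, and
suppose that $j'-j\geq r+s$. If $\partial^{r+s}(FG)\in\mc{P}$, then
$(\partial^rF)(\partial^sG)\in\mc{P}$.
\end{lemma}

\begin{proof}
We have
$\partial^{r+s}(FG)=\sum_i\binom{r+s}{i}(\partial^iF)(\partial^{r+s-i}G)$.
In each term the two factors act at disjoint sets of sites, so they commute.
For $i\neq r$ one of them lies in $\mc{P}$, and hence so does the term. The
remaining coefficient $\binom{r+s}{r}$ is nonzero in characteristic zero.
\end{proof}

\section{Projective simplicity}
\label{sec5}

We first prove Proposition~\ref{prop0.4}. Here $t_i=1$ for all $i$, and
$a,b$ are as in Lemma~\ref{lem:ab}.

\begin{proposition}
\label{prop:Hsimple}
Every nonzero graded ideal $J$ of $\kappa\langle C\rangle$ with
$H(CJC)\subseteq J$ has finite codimension.
\end{proposition}

\begin{proof}
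Suppose not. By Lemma~\ref{lem:RRZ}, $J$ lies in a graded prime ideal
$\mf{p}$ of infinite codimension. Regard $J$ and $\mf{p}$ as ideals on
$\mb{Z}$ by setting $J_{pq}=J_{q-p}$ and $\mf{p}_{pq}=\mf{p}_{q-p}$, and let
$\mc{P}=\mc{R}(\mf{p})$. As $\mf{p}$ is prime and does not contain $C$, an
inclusion $C^ivC^j\subseteq\mf{p}$ implies $v\in\mf{p}$. Thus, for any
$p\leq q$, an operator $F\in E_{pq}$ lies in $\mc{P}$ if and only if
$\im F\subseteq\mf{p}$.

The right ideal $\mc{Q}=\mc{P}_\infty$ is proper, stable on every interval,
and invariant under translation of the sites. It is nonzero by
\eqref{eq:iterate}. By Lemma~\ref{lem:control} there are $F,G\in\mc{Q}$ such
that $F'=[a_j,F]$ and $G'=[b_{j'+1},G]$ have finite orders, say $r$ and $s$.
Let $G'(N)$ be the translate of $G'$ by $N$ sites to the right. For all
large $N$, Lemma~\ref{lem:bridge} gives $F'G'(N)\in\mc{Q}$, and then
Lemma~\ref{lem:leibniz} gives
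\[
(\partial^rF')\,(\partial^sG'(N))\in\mc{P}.
\]
Choose $v\in\im\partial^rF'$ and $w\in\im\partial^sG'$, neither lying in
$\mf{p}$. We conclude that $vC^Nw\subseteq\mf{p}$ for all large $N$. This is
impossible, because $\mf{p}$ is prime and contains no power of $C$.
\end{proof}

We are now in a position to prove Theorem~\ref{thm0.2}(b).

\begin{theorem}
\label{thm:simple}
An admissible algebra $A$ is projectively simple. Every nonzero ideal of
$A$, graded or not, has finite codimension.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:RRZ}(b) it suffices to consider graded ideals. Suppose
that a nonzero graded ideal has infinite codimension. Extend it to $A_K$,
and let $I\subseteq K\langle V\rangle$ be the preimage. Since $A$ is
generated in degree $1$, the spaces $I_{pq}=I_{q-p}$ form a proper ideal on
$\mb{Z}$. Let $J^\lambda$ be as in Proposition~\ref{prop:limit}.

The forms $\phi_i^\infty$ do not depend on $i$. So $J^\infty$ comes from a
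graded ideal $J$ of $\kappa\langle C\rangle$, and $H(CJC)\subseteq J$ with
all $t_i=1$. By Proposition~\ref{prop:basic}(b), in some degree $N$ we have
\[
\codim J_N\leq\codim I_N<m^N=\dim C^{\otimes N}.
\]
Hence $J\neq0$, and Proposition~\ref{prop:Hsimple} shows that
$J^\infty_{0d}=C_{0d}$ for some $d$.

The set $\Sigma=\{\lambda:J_{0d}^\lambda\neq C_{0d}\}$ is Zariski closed in
$\mb{P}^1(\kappa)$ and does not contain $\infty$. It is therefore a finite
subset of $\kappa$, and we may choose an integer $j>0$ with
$\Sigma\cap(\Sigma-j)=\emptyset$. Since
$\phi^\lambda_{i+j}=\phi_i^{\lambda+j}$, we have
$J^\lambda_{j,j+d}=J^{\lambda+j}_{0d}$. So for each $\lambda$ at least one
of $J^\lambda_{0d}$ and $J^\lambda_{j,j+d}$ is the whole space. Thus
$J^\lambda_{0,j+d}=C_{0,j+d}$ for all $\lambda$, contradicting
Proposition~\ref{prop:limit}(b).
\end{proof}

\section{Growth of modules}
\label{sec6}

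Projective simplicity does not by itself rule out small modules, because
they might be faithful. In this section we repeat the argument of
Proposition~\ref{prop:Hsimple} on a finite interval, without translation
invariance. We first need a substitute for the prime ideal $\mf{p}$.

A \emph{module on $[-L,L]$} is a sequence of finite-dimensional spaces
$P_{-L},\dots,P_L$ with linear maps $P_i\otimes C\to P_{i+1}$. Submodules
and quotients are defined in the obvious way. The spaces
$\{w\in C_{pq}:P_pw=0\}$ form an ideal $\ann P$ on $[-L,L]$, which can only
grow when we pass to a subquotient. We call $P$ \emph{long} if $\ann P$ is
proper, that is, if $P_{-L}C_{-L,L}\neq0$.

\begin{lemma}
\label{lem:transitive}
Let $\nu\geq 0$ and $\ell_0\geq 1$ be integers, and put
$L=32^{\nu+1}\ell_0$. Let $P$ be a long module on $[-L,L]$ with
$\dim P_0\leq2^\nu$. Then for some integer $\ell$ with
$\ell_0\leq\ell\leq L/32$, the restriction of $P$ to $[-32\ell,32\ell]$ has
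a long subquotient $P'$ such that
\begin{equation}
\label{eq:transitive}
vC_{-\ell,\ell}=P'_\ell\qquad\text{for all }0\neq v\in P'_{-\ell}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $\nu$. Replace $P$ by the submodule generated by
$P_{-L}$, and then factor out the submodule formed by the $v\in P_i$ with
$vC_{iL}=0$. The result is still long. Put $\ell=L/32$. If $P$ satisfies
\eqref{eq:transitive}, we are done.

Otherwise, choose $0\neq v\in P_{-\ell}$ for which it fails. Restrict $P$ to
$[-\ell,\ell]$, and let $Q$ be the submodule generated by $v$. Then $Q$ is
long, because $vC_{-\ell,L}\neq0$. Also $P/Q$ is long, because
$P_{-\ell}C_{-\ell,\ell}=P_\ell\neq Q_\ell$. In particular, both $Q_0$ and
$(P/Q)_0$ are nonzero. So $\nu\geq1$, and one of these spaces has dimension
at most $2^{\nu-1}$. Apply the inductive hypothesis to the corresponding
module.
\end{proof}

The Hilbert function of a module might have occasional large values. We
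therefore only assume a bound at most of the vertices.

\begin{proposition}
\label{prop:finite}
Let $D\geq2$ be a power of $2$, let $L=32D^6$, and let all the $t_i$ be
nonzero. Suppose that each vertex of $[-2L,2L]$ is declared good or bad, in
such a way that for every integer $\ell\geq1$ fewer than $\ell$ bad vertices
lie in $[-32\ell,32\ell]$. Then there is no proper $t$-stable ideal $J$ on
$[-2L,2L]$ with $\codim J_{pq}\leq D$ for all good vertices $p\leq q$.
\end{proposition}

\begin{proof}
Suppose that $J$ exists. The vertex $0$ is good, and so is some vertex
$p_0\leq-L$. The spaces $P_i=C_{p_0,i}/J_{p_0,i}$ form a long module on
$[-L,L]$ which is annihilated by $J$, and $\dim P_0\leq D$. Apply
Lemma~\ref{lem:transitive} with $2^\nu=\ell_0=D$. We obtain $\ell\geq D$ and
a long module $P'$ on $[-32\ell,32\ell]$ which is annihilated by $J$ and
satisfies \eqref{eq:transitive}. Any $\ell$ consecutive vertices of this
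interval include a good one.

Let $\mc{P}=\mc{R}(\ann P')$, a proper right ideal of $E$, and measure
orders with respect to $\mc{P}$. By \eqref{eq:iterate},
\begin{equation}
\label{eq:high}
\{Z\in E_{pq}:\im Z\subseteq J_{pq}\}\subseteq\mc{P}_{D+1}
\qquad\text{for }-22\ell\leq p\leq q\leq22\ell .
\end{equation}

We claim that no $F\in E_{-20\ell,20\ell}$ has order exactly $D$. Choose
good vertices $p\in[-22\ell,-21\ell]$ and $q\in[21\ell,22\ell]$. If $F$ has
order $D$, then $F,\partial F,\dots,\partial^DF$ lie in $E_{pq}$ and have
orders $D,D-1,\dots,0$. So
\[
\mc{P}_0\cap E_{pq}\supsetneq\mc{P}_1\cap E_{pq}\supsetneq\dots\supsetneq
\mc{P}_{D+1}\cap E_{pq}.
\]
By \eqref{eq:high}, these right ideals correspond to subspaces of $C_{pq}$
containing $J_{pq}$. This contradicts $\codim J_{pq}\leq D$, and proves the
claim. It follows that the proper right ideal $\mc{Q}=\mc{P}_D$ is stable on
$[-20\ell,20\ell]$.

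Next choose good vertices $p\in[-5\ell,-4\ell]$ and $q\in[-3\ell,-2\ell]$.
Then $\dim C_{pq}\geq2^\ell>D$, so $J_{pq}\neq0$, and
$\mc{Q}\cap E_{pq}\neq0$ by \eqref{eq:high}. We apply
Lemma~\ref{lem:control}(a) here, and Lemma~\ref{lem:control}(b) in the same
way to the right of $0$. This gives vertices $j\in[-5\ell,-2\ell]$ and
$j'\in[2\ell,5\ell]$, and operators
\[
F\in\mc{Q}\cap E_{-6\ell,j},\qquad G\in\mc{Q}\cap E_{j',6\ell},
\]
such that $F'=[a_j,F]$ and $G'=[b_{j'+1},G]$ have orders $r,s<D\leq\ell$.

Since $j'-j\leq10\ell$, Lemma~\ref{lem:bridge} applies, and
$F'G'\in\mc{Q}$. By stability,
$\partial^{r+s}(F'G')\in\mc{Q}\subseteq\mc{P}$. Since
$j'-j\geq4\ell\geq r+s$, Lemma~\ref{lem:leibniz} now gives
\begin{equation}
\label{eq:inP}
(\partial^rF')(\partial^sG')\in\mc{P}.
\end{equation}
On the other hand, $\partial^rF'$ lies in $E_{-32\ell,-\ell}$ but not in
$\mc{P}$. So there are $v\in P'_{-32\ell}$ and
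$w_1\in\im\partial^rF'\subseteq C_{-32\ell,-\ell}$ with $vw_1\neq0$.
Likewise there is $w_2\in\im\partial^sG'\subseteq C_{\ell,32\ell}$ with
$P'_\ell w_2\neq0$. By \eqref{eq:transitive},
\[
vw_1C_{-\ell,\ell}\,w_2=P'_\ell w_2\neq0,
\]
which contradicts \eqref{eq:inP}.
\end{proof}

The next result completes the proof of Theorem~\ref{thm0.2}.

\begin{theorem}
\label{thm:growth}
Let $A$ be admissible, and let $M$ be a finitely generated,
infinite-dimensional left or right $A$-module. Then $\GKdim M\geq13/12$.
\end{theorem}

\begin{proof}
Suppose first that $M$ is a right module, and extend scalars to $K$. If $W$
is a finite-dimensional generating subspace, then the graded module
associated to the filtration $WA_{\leq i}$ has the same growth as $M$. So we
may assume that $M$ is graded and generated by $M_0$. Then
$d_i=\dim M_i\geq1$ for all $i\geq0$. The spaces
\[
I_{pq}=\{f\in V_{pq}:M_pf=0\}
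\]
form a proper ideal on $[0,\infty)$ containing the relations of $A$, and
$\codim I_{pq}\leq d_pd_q$.

Fix $N\geq1$, and define $d$ by $\sum_{i=0}^{9N}d_i=9Nd$, so that $d\geq1$.
By Proposition~\ref{prop:limit} there is a $\lambda$ such that $J^\lambda$
is proper on $[0,9N]$. By \eqref{eq:t}, $t^\lambda_i$ vanishes for at most
two values of $i$, and these are consecutive. So it has no zero on at least
one of the intervals $[0,3N]$ and $[6N,9N]$. Call this interval $\mb{I}$.
Stability on $\mb{I}$ does not involve the $t_i$ with $i\notin\mb{I}$, and
we replace those by $1$.

Call a vertex $i\in[0,9N]$ bad if $d_i>2000d$. There are at most $9N/2000$
bad vertices. Let $D$ be the least power of $2$ with $D\geq(2000d)^2$. Then
$\codim J^\lambda_{pq}\leq D$ whenever $p$ and $q$ are good.

Call a vertex \emph{crowded} if for some $\ell\geq1$ at least $\ell$ bad
vertices lie within distance $32\ell$ of it. Each crowded vertex is the
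centre of an interval in which the proportion of bad vertices is at least
$1/65$. By the Vitali covering lemma, there is a disjoint subfamily of these
intervals whose threefold enlargements cover the crowded vertices. So the
number of crowded vertices is at most
\[
3\cdot65\cdot\frac{9N}{2000}<N.
\]
Hence some vertex in the middle third of $\mb{I}$ is not crowded. Taking it
as the origin in Proposition~\ref{prop:finite}, we see that
\[
N<64D^6\leq 64\cdot2^6\,(2000d)^{12}.
\]
Thus $\sum_{i\leq9N}d_i\geq cN^{13/12}$ for an absolute constant $c>0$, as
required.

For a left module, use the ideal $I_{pq}=\{f\in V_{pq}:fM_{-q}=0\}$ on
$(-\infty,0]$ and argue in the same way.
\end{proof}

\section{Generic quadratic algebras}
\label{sec7}

It remains to deal with the values of $r$ away from the threshold. The
following is a more detailed form of Theorem~\ref{thm0.1}.

\begin{theorem}
\label{thm:generic}
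Let $\Lambda$ be a generic quadratic algebra with $n\geq4$ generators and
$r$ relations.
\begin{enumerate}
\item If $r<n^2/4$, then $\Lambda$ has an infinite-dimensional proper graded
factor ring.
\item If $r=n^2/4$, then $\Lambda$ is projectively simple.
\item If $r>n^2/4$, then $\Lambda$ is finite-dimensional.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) At $t_0=2/n<1$ we have $1-nt_0+rt_0^2<0$. So $\Lambda$ is
infinite-dimensional, and $1-nt_0+rt_0^2+t_0^N<0$ for large $N$. By
Theorem~\ref{thm:GS}, $\Lambda/(f)$ is infinite-dimensional for every
$0\neq f\in\Lambda_N$.

(b) This is Lemma~\ref{lem:examples}(a) together with
Theorem~\ref{thm:simple}.

(c) A quadratic algebra vanishes in degree $N$ if and only if one of
finitely many integer polynomials in the coefficients of its relations is
nonzero. So it is enough to find one finite-dimensional algebra, over some
field of characteristic zero, with $n$ generators and
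$\lfloor n^2/4\rfloor+1$ quadratic relations. Put $m=\lfloor n/2\rfloor$,
and let $A$ be admissible. If $n=2m$, we add any new quadratic relation to
$A$ and apply Theorem~\ref{thm:simple}.

Let $n=2m+1$, and put $v_i=x_i-y_i$. We claim that
\begin{equation}
\label{eq:span}
A_N=\sum_iv_iA_{N-1}+\sum_iA_{N-1}x_i\qquad(N\geq1).
\end{equation}
By Lemma~\ref{lem:reduction} it suffices to check this in $B$. There it
holds because each form $\sigma_w(x)$ has nonnegative integer coefficients,
and so is not proportional to $x-y$.

Now adjoin a generator $z$ to $A$, together with the $m+1$ relations
\[
zv_i=x_iz\quad(1\leq i\leq m),\qquad z^2=v_1^2 .
\]
The resulting algebra $\Gamma$ has $m^2+m+1=\lfloor n^2/4\rfloor+1$
relations. Let $A'$ be the image of $A$ in $\Gamma$. For $f\in A'$ we have
$z(v_if)z=x_i(zfz)$ and $z(fx_i)z=(zfz)v_i$. By \eqref{eq:span} and
induction on the degree, $zA'z\subseteq A'$. Hence $\Gamma=A'+A'zA'$.
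Moreover, in $\Gamma$ we have
\[
v_1^4=z^4=zv_1^2z=x_1^2z^2=x_1^2v_1^2 .
\]
The element $(v_1^2-x_1^2)v_1^2$ is nonzero in the domain $B$, and hence in
$A$, by Proposition~\ref{prop:basic}(a). So $A'$ is finite-dimensional by
Theorem~\ref{thm:simple}, and therefore so is $\Gamma$.
\end{proof}

\begin{thebibliography}{BBBG}

\bibitem[An]{An}
D.~J. Anick, \emph{Generic algebras and CW complexes}, Algebraic topology
and algebraic $K$-theory (Princeton, 1983), Ann. of Math. Stud. 113,
Princeton Univ. Press, 1987, 247--321.

\bibitem[BG]{BG}
J.~P. Bell and B.~Greenfeld, \emph{Noncommutative point spaces of symbolic
dynamical systems}, arXiv:2402.06612.

\bibitem[BBBG]{BBBG}
D.~Burgarth, S.~Bose, C.~Bruder and V.~Giovannetti, \emph{Local
controllability of quantum networks}, Phys. Rev. A \textbf{79} (2009),
060305.

\bibitem[BM]{BM}
M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math.
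Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 151--194.

\bibitem[Di]{Di}
J.~Dixmier, \emph{Enveloping algebras}, Graduate Studies in Mathematics 11,
Amer. Math. Soc., 1996.

\bibitem[Er]{Er}
M.~Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra
Comput. \textbf{22} (2012), no.~5; arXiv:1206.0490.

\bibitem[GS]{GS}
E.~S. Golod and I.~R. Shafarevich, \emph{On the class field tower}, Izv.
Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem[IS]{IS}
N.~Iyudu and S.~Shkarin, \emph{Finite dimensional semigroup quadratic
algebras with the minimal number of relations}, Monatsh. Math. \textbf{168}
(2012), 239--252.

\bibitem[KL]{KL}
G.~R. Krause and T.~H. Lenagan, \emph{Growth of algebras and
Gelfand--Kirillov dimension}, revised edition, Graduate Studies in
Mathematics 22, Amer. Math. Soc., 2000.

\bibitem[PP]{PP}
A.~Polishchuk and L.~Positselski, \emph{Quadratic algebras}, University
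Lecture Series 37, Amer. Math. Soc., 2005.

\bibitem[RRZ]{RRZ}
Z.~Reichstein, D.~Rogalski and J.~J. Zhang, \emph{Projectively simple
rings}, Adv. Math. \textbf{203} (2006), 365--407; arXiv:math/0401098.

\bibitem[Sh]{Sh}
N.~Shiraishi, \emph{Proof of the absence of local conserved quantities in
the XYZ chain with a magnetic field}, Europhys. Lett. \textbf{128} (2019),
17002.

\bibitem[Sm]{Sm}
A.~Smoktunowicz, \emph{GK-dimension of algebras with many generic
relations}, Glasg. Math. J. \textbf{51} (2009), 253--256.

\bibitem[SB]{SB}
A.~Smoktunowicz and L.~Bartholdi, \emph{Images of Golod--Shafarevich
algebras with small growth}, Q. J. Math. \textbf{65} (2014), 421--438.

\bibitem[SZ]{SZ}
D.~R. Stephenson and J.~J. Zhang, \emph{Growth of graded Noetherian rings},
Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

\end{thebibliography}

\end{document}
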